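\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\newtheorem{acor}[athm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\spl}{\mathrm{sp}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
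\DeclareMathOperator{\Cr}{Cr}

\begin{document}
\title[Geometrical finiteness over finite fields]
{Geometrical finiteness for Cremona groups and birational automorphism groups of surfaces over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the birational automorphism group of every smooth projective surface over a finite field acts geometrically finitely on the infinite-dimensional hyperbolic space of Picard--Manin classes. Its cusps come from fibrations of genus zero and one.

In particular, the plane Cremona group over a finite field is relatively hyperbolic. We also determine when the birational automorphism group is finitely generated and when it is convex-cocompact. Finally, we show that the Cremona transformations whose base points are rational over $\FF_q$ form a relatively hyperbolic group of type $\mathrm F_q$ and not of type $\mathrm F_{q+1}$.
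\end{abstract}

\maketitle

\section{Introduction}

\subsection{Geometrical finiteness}
A group acting properly on a hyperbolic space is geometrically finite if it preserves a convex set whose quotient consists of a compact part and finitely many cusps. Kikuta \cite{Kik} and, for complex K3 surfaces, Takatsu \cite{Tak} proved that automorphism groups of K3 surfaces have this property. Kikuta's proof rests on the cone conjecture, and it also covers Enriques surfaces, Coble surfaces and irreducible symplectic varieties. Consequently these groups are relatively hyperbolic.

The largest groups of birational transformations of surfaces belong to rational surfaces. They act on a hyperbolic space of infinite dimension \cite{Man,Can}, and this action is the main tool in the modern study of the plane Cremona group $\Bir(\PP^2_k)$. One would like to know how closely the Cremona group resembles a Kleinian group of finite type. The action is proper exactly when $k$ is finite, so this is the setting in which geometrical finiteness can hold. We show that it does hold, for every surface.

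\subsection{Main results}
Throughout the paper, $k$ is a finite field, and $X$ is a smooth projective geometrically connected surface over $k$. All maps are defined over $k$ unless we say otherwise. A \emph{model} of $X$ is a smooth projective surface equipped with a birational map to $X$. The N\'eron--Severi groups of all models together define a hyperbolic space $\HH_X$. Geometrical finiteness in this space is made precise in Definition \ref{dfn-gf}. It includes the requirement that the invariant convex set be locally compact.

\begin{athm}\label{thm-main}
The representation
\[
\Bir(X)\to\Isom(\HH_X)
\]
is geometrically finite. Its maximal parabolic subgroups are exactly the infinite groups among the stabilizers of fibrations of genus zero or one on models of $X$. They form finitely many conjugacy classes.
\end{athm}

No assumption is made on the characteristic or on the Kodaira dimension, and the proof does not use the cone conjecture.

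\begin{acor}[Corollaries \ref{cor-relhyp} and \ref{cor-fg}]\label{intro-relhyp}
\leavevmode
\begin{enumerate}
\item $\Bir(X)$ is hyperbolic relative to finitely many stabilizers of fibrations of genus zero or one. In particular, $\Bir(\PP^2_k)$ is a non-elementary relatively hyperbolic group.
\item $\Bir(X)$ is finitely generated if and only if no model of $X$ has a fibration of genus zero. In that case it is of type $\mathrm F_\infty$.
\end{enumerate}
\end{acor}

We also describe the limit set and characterize convex-cocompactness, in parallel with the results of \cite{Kik} for K3 surfaces.

\begin{acor}[Theorem \ref{thm-limit}]\label{intro-limit}
Suppose that $X$ is geometrically rational or has Kodaira dimension zero.
\begin{enumerate}
\item A nonzero nef class $\xi$ on a model $Y$ with $\xi^2=0$ and $K_Y\cdot\xi\le0$ is either proportional to the fiber class of a fibration of genus zero or one, or a conical limit point of $\Bir(X)$.
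\item $\Bir(X)$ is convex-cocompact if and only if no model has a fibration of genus zero and every fibration of genus one has a finite stabilizer.
\end{enumerate}
\end{acor}

The Cremona group itself is not finitely generated, but the method also applies to a natural family of finitely generated subgroups. Let $\Cr_q^{\spl}$ be the group of birational transformations of $\PP^2_{\FF_q}$ all of whose base points, including the infinitely near ones, are $\FF_q$-rational. Every finitely generated subgroup of $\Bir(\PP^2_{\overline{\FF}_p})$ is contained in one of these groups.

\begin{athm}[Theorem \ref{thm-split}]\label{intro-split}
The group $\Cr_q^{\spl}$ is geometrically finite. It is hyperbolic relative to
\[
\PGL_2\bigl(\FF_q[x,(x^q-x)^{-1}]\bigr)\rtimes\PGL_2(\FF_q)
\]
and finitely many finitely generated virtually abelian subgroups. It is of type $\mathrm F_q$, hence finitely presented, and it is not of type $\mathrm F_{q+1}$.
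\end{athm}

The convex set behind these results consists of the nef classes $D$ with $D^2=1$ and $K\cdot D\le0$. For a K3 surface it is the usual slice of the nef cone. For a rational surface it has infinite dimension, but over a finite field its closure turns out to be locally compact. To describe its quotient, we run the minimal model program directed by $D$. This writes $D^2=1$ as a sum of nonnegative terms, see \eqref{eq-key}. The identity forces $D$ to lie deep in a cusp of genus zero, deep in a cusp of genus one, or near a polarization of bounded degree.

\subsection{Related works}
\begin{enumerate}
\item The statement of Theorem \ref{thm-main} is modeled on \cite{Kik,Tak}. As in \cite{Kik}, we use Totaro's observation \cite{Tot1} that integral isotropic vectors define disjoint horoballs. A general theory of geometrical finiteness in infinite dimension is developed by Das--Simmons--Urba\'nski \cite{DSU}.

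\item The plane Cremona group is acylindrically hyperbolic by work of Cantat--Lamy \cite{CL}, Dahmani--Guirardel--Osin \cite{DGO} and Lonjou \cite{Lon1}; see also Shepherd-Barron \cite{SB} for finite fields. This property is weaker than non-elementary relative hyperbolicity. The relation between individual parabolic transformations and fibrations is due to Gizatullin, Cantat and Diller--Favre, see \cite{Can,DF}. Genevois--Lonjou--Urech \cite{GLU} study Cremona groups over finite fields by means of cube complexes and Neretin groups.

\item The closest earlier work is that of Lonjou \cite{Lon2,Lon3}, for $\PP^2$ over an algebraically closed field. She introduced essentially the same convex set, described its Voronoi tessellation, and found that cells meeting at infinity are related by Jonqui\`eres maps or by maps with at most nine base points. She proved that the resulting graph is Gromov hyperbolic, and asked whether the action on it is acylindrical. Our contributions are the local compactness, a reduction theory for all geometrically rational surfaces over $k$, and the resulting cocompactness outside the cusps. Corollary \ref{cor-acyl} is a finite field counterpart of the statement she asked about.

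\item Lemma \ref{lem-mmp} is the usual first step of the Noether--Fano method and the Sarkisov program \cite{Isk}. Related estimates for the infinite Weyl group appear in Blanc--Cantat \cite{BC}. Lemma \ref{lem-halphen} is a special case of a result of Totaro \cite{Tot2}.
\end{enumerate}

\subsection{Organization of the paper}
Section \ref{sec-prelim} fixes the definitions. Section \ref{sec-proof} contains a criterion for geometrical finiteness, the reduction theory for nef classes, and the proof of Theorem \ref{thm-main}. The remaining results are proved in Section \ref{sec-appl}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Geometrically finite representations}
Let $L$ be an abelian group with an integral symmetric bilinear form. We assume that $L$ is a directed union of primitive sublattices of signature $(1,n)$, where $n$ may vary. Fix $h\in L$ with $h^2>0$, and put $o:=h/\sqrt{h^2}$. The formula $\|v\|^2:=2(v\cdot o)^2-v^2$ defines a norm on $L_\RR$. In the completion, we set
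\[
\HH:=\{x\mid x^2=1,\ x\cdot o>0\},\qquad \cosh d(x,y):=x\cdot y .
\]
This is a complete ${\rm CAT}(-1)$ space. The geodesic $[x,y]$ consists of the normalized nonnegative combinations of $x$ and $y$. The boundary $\partial\HH$ is the set of rays spanned by isotropic vectors $e$ with $e\cdot o>0$. All isotropic vectors below are taken with this sign. The open horoballs at $e$ are the convex sets
\[
B_e(\epsilon):=\{x\in\HH\mid x\cdot e<\epsilon\}.
\]
For $x,y\in\HH$ and isotropic $e,e'$, we have
\begin{gather}
2\cosh d(x,y)-2\le\|x-y\|^2,\label{eq-norm}\\
|\log(x\cdot e)-\log(y\cdot e)|\le d(x,y),\label{eq-lip}\\
e\cdot e'\le2(x\cdot e)(x\cdot e').\label{eq-disj}
\end{gather}
The first inequality is immediate. The other two follow from the Cauchy--Schwarz inequality in the negative definite space $x^\perp$.

Let a group $G$ act isometrically on $\HH$. The action is \emph{proper} if $\{g\in G\mid d(o,go)\le R\}$ is finite for every $R$. A point $\xi\in\partial\HH$ is a \emph{parabolic point} if its stabilizer is infinite and contains no loxodromic element. The stabilizer then fixes the vectors of the ray $\xi$, and it is called a \emph{maximal parabolic subgroup}. The point $\xi$ is a \emph{conical limit point} if the geodesic ray $[o,\xi)$ returns at arbitrarily large times to some bounded neighborhood of the orbit $Go$.

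\begin{lem}\label{lem-parabolic}
Suppose that the action is proper. Let $C\subset\HH$ be closed, convex and $G$-invariant, and let $r$ be a geodesic ray from a point $x\in C$ to a parabolic point $\xi$. Then $r$ lies in $C$, and $d(r(t),Go)\to\infty$ as $t\to\infty$.
\end{lem}

\begin{proof}
Let $g_1,g_2,\dots$ be distinct elements of the stabilizer of $\xi$. The points $g_nx$ lie on one horosphere at $\xi$ and leave every bounded set. Hence the segments $[x,g_nx]\subset C$ converge to $r$, and $r$ lies in $C$.

For each $n$, we have $d(r(t),g_nr(t))\to0$. On the other hand, a point within distance $R$ of $Go$ is moved by a distance at most $1$ by no more than $\#\{g\mid d(o,go)\le2R+1\}$ elements. This proves the second claim.
\end{proof}

\begin{dfn}\label{dfn-gf}
A representation $G\to\Isom(\HH)$ is \emph{geometrically finite} if the action is proper and there exist
\begin{enumerate}
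\item a nonempty closed convex $G$-invariant subset $C\subset\HH$ whose closed balls are compact, and
\item a $G$-invariant family of pairwise disjoint open horoballs $B_\xi$, one at each parabolic point $\xi$,
\end{enumerate}
such that $(C\setminus\bigcup_\xi B_\xi)/G$ is compact. It is \emph{convex-cocompact} if the action is proper and there is a set $C$ as in (1) with $C/G$ compact.
\end{dfn}

In finite dimension these are the usual notions \cite{Bow}. In general, $C$ is a proper Gromov hyperbolic space, and the action on $C$ is cusp uniform. This is Gromov's definition of relative hyperbolicity. It does not require $G$ to be finitely generated.

\begin{thm}[{\cite[Definition 3.3 and Theorem 1.1]{Hru}}]\label{thm-hruska}
Let $G\to\Isom(\HH)$ be geometrically finite, and let $P_1,\dots,P_s$ represent the conjugacy classes of maximal parabolic subgroups. Then $G$ is hyperbolic relative to $P_1,\dots,P_s$, in the equivalent senses of Gromov, Bowditch and Osin. In particular, $G$ has a finite presentation relative to $P_1,\dots,P_s$.
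\end{thm}

A relatively hyperbolic group is \emph{non-elementary} if it is not virtually cyclic and the $P_i$ are proper subgroups.

\subsection{Groups and cones in algebraic geometry}
For a model $Y$, we write $\overline Y:=Y_{\overline k}$, and we let $N^1(Y)$ be the group of line bundles on $Y$ modulo numerical equivalence. Intersection numbers are computed on $\overline Y$, and $N^1(Y)_\RR$ is the Galois-invariant part of $N^1(\overline Y)_\RR$. We identify a class with its pullbacks under birational morphisms, and put
\[
L_X:=\varinjlim_Y N^1(Y).
\]
The associated hyperbolic space is $\HH_X$. The group $\Bir(X)$ acts on the system of models, hence on $L_X$ and $\HH_X$. An isomorphism between the underlying surfaces of two models induces an element of $\Bir(X)$.

For $D\in N^1(Y)_\RR$, neither the nefness of $D$ nor the number $K\cdot D:=K_Y\cdot D$ depends on $Y$. Therefore
\[
\N_X:=\{D\in(L_X)_\RR\mid D\text{ is nef},\ D^2=1,\ K\cdot D\le0\}
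\]
is a convex $\Bir(X)$-invariant subset of $\HH_X$.

Let $Y\to S$ be a morphism of models. Over $\overline k$, it is a sequence of blow-ups of points $p$, possibly infinitely near. Let $E_p$ be the total transform of the exceptional curve over $p$. These classes are pairwise orthogonal, $E_p^2=-1$, and $K_Y=K_S+\sum E_p$. Every $D\in N^1(Y)_\RR$ has the form
\begin{equation}\label{eq-decomp}
D=D_S-\sum_pm_pE_p,
\end{equation}
where $D_S$ is the pushforward of $D$. The function $p\mapsto m_p$ is Galois-invariant. If $D$ is nef, then $D_S$ is nef and $m_p\ge0$. In this case we also have $m_{p'}\le m_p$ whenever $p'$ is infinitely near to $p$, because $E_p-E_{p'}$ is effective.

A \emph{fibration} is a morphism $\varphi\colon Y\to B$ from a model onto a curve with $\varphi_*\mathcal O_Y=\mathcal O_B$. Its \emph{genus} is the arithmetic genus of a general geometric fiber. Thus quasi-elliptic fibrations have genus one. Let $\E_X\subset L_X$ be the set of primitive vectors proportional to the fiber class of a fibration of genus zero or one. Every $e\in\E_X$ is nef and satisfies $e^2=0$ and $K\cdot e\le0$. The class $e$ determines the fibration up to a change of model, so its stabilizer $\Bir(X)_e$ is the group of transformations permuting the fibers.

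\section{Proof of Theorem \ref{thm-main}}\label{sec-proof}

\subsection{General statement}
We keep the notation $L$, $h$, $o$, $\HH$ of Section 2.1.

\begin{thm}\label{thm-general}
Let $G$ act by isometries on $L$, preserving $\HH$ and acting properly on it. Let $\N\subset\HH$ be a $G$-invariant convex set containing $o$, and let $\E\subset L$ be a $G$-invariant set of primitive isotropic vectors. Assume the following:
\begin{enumerate}
\item bounded subsets of $\N$ are totally bounded;
\item for $x\in\N$ and $e\in\E$, the ray $[x,e)$ lies in $\N$;
\item for every $0<\epsilon\le1/2$, the set $\N\setminus\bigcup_{e\in\E}B_e(\epsilon)$ lies in a bounded neighborhood of $Go$.
\end{enumerate}
Then $G\to\Isom(\HH)$ is geometrically finite, and $\E/G$ is finite. The parabolic points are the $e\in\E$ whose stabilizer $G_e$ is infinite. The endpoint of a ray $[o,\xi)\subset\N$ either belongs to $\E$ or is a conical limit point.
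\end{thm}

Let $N$ be the closure of $\N$. Its closed balls are compact by (1), and it also satisfies (2). For $e\in\E$, the number $h\cdot e$ is a positive integer. We can therefore fix $0<\epsilon\le1/2$ such that $o$ lies in none of the horoballs $B_e:=B_e(\epsilon)$. Distinct $e,e'\in\E$ satisfy $e\cdot e'\ge1$. By \eqref{eq-disj}, the closed horoballs $\overline{B_e}$ are pairwise disjoint. Set
\[
N_0:=N\setminus\bigcup_{e\in\E}B_e,\qquad \Sigma_e:=\{x\in N\mid x\cdot e=\epsilon\}\subset N_0 .
\]

\begin{lem}\label{lem-thick}
The quotients $N_0/G$ and $\Sigma_e/G_e$ are compact, and $\E/G$ is finite. A bounded subset of $N$ meets only finitely many $\overline{B_e}$.
\end{lem}

\begin{proof}
If $x\in N_0$, $y\in\N$ and $d(x,y)<\log2$, then $y$ lies in no $B_e(\epsilon/2)$ by \eqref{eq-lip}. Condition (3) for $\epsilon/2$ shows that the closed set $N_0$ lies in a bounded neighborhood of $Go$. Thus $N_0=G\Omega$ for a compact set $\Omega$.

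Suppose that $\overline{B_e}$ meets a given bounded subset of $N$. Move from a point of the intersection a distance $1$ towards $e$. We reach a point $x_e\in N$ whose open unit ball lies in $B_e$. The points $x_e$ form a bounded $1$-separated subset of $N$, so there are finitely many of them.

Let $e_1,\dots,e_s$ be the vectors whose closed horoballs meet $\Omega$. Each $\Sigma_e$ meets the ray $[o,e)$, so it is nonempty. If $gy\in\Sigma_e$ with $y\in\Omega$, then $g^{-1}e$ is one of the $e_i$. Hence $\E/G$ is finite. Moreover, choosing $g_i$ with $g_ie_i=e$ whenever possible, we get $\Sigma_e\subset G_e\bigl(\bigcup_ig_i\Omega\bigr)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-general}]
A geodesic ray which eventually stays in $B_e$ ends at $e$. Since the horoballs are disjoint, a ray in $N$ whose endpoint is not in $\E$ returns to $N_0$ at arbitrarily large times. Its endpoint is thus a conical limit point. By Lemma \ref{lem-parabolic}, every parabolic point belongs to $\E$. Conversely, the stabilizer of the ray spanned by $e\in\E$ fixes the primitive vector $e$. So $e$ is parabolic whenever $G_e$ is infinite.

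It remains to cut off the horoballs with finite stabilizer. If $G_e$ is finite, then $\Sigma_e$ is compact by Lemma \ref{lem-thick}. Its closed convex hull $Q_e\subset N\cap\overline{B_e}$ is bounded, hence compact. Define
\[
C:=N_0\ \cup\bigcup_{G_e\text{ infinite}}(N\cap\overline{B_e})\ \cup\bigcup_{G_e\text{ finite}}Q_e .
\]
This set is $G$-invariant. It is closed by the last claim of Lemma \ref{lem-thick}.

To see that $C$ is convex, let $\sigma\subset N$ be a segment with endpoints in $C$, and let $G_e$ be finite. If $\sigma\cap\overline{B_e}$ is nonempty, it is a segment. Each of its endpoints lies in $\Sigma_e$ or is an endpoint of $\sigma$, so it lies in $C\cap\overline{B_e}=Q_e$. Hence $\sigma\cap\overline{B_e}\subset Q_e$. This proves $\sigma\subset C$.

Removing the horoballs at parabolic points from $C$ leaves $N_0$ and finitely many orbits of the compact sets $Q_e$. The quotient of this set by $G$ is compact.
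\end{proof}

\subsection{Finiteness over a finite field}
Let $h$ be an ample class on $X$, and let $o=h/\sqrt{h^2}$. The first two lemmas are standard consequences of boundedness.

\begin{lem}\label{lem-proper}
$\Bir(X)$ acts properly on $\HH_X$.
\end{lem}

\begin{proof}
The closure of the graph of $g$ is a geometrically integral surface in $X\times X$. Its degree with respect to $\mathrm{pr}_1^*h+\mathrm{pr}_2^*h$ is $2h^2+2h\cdot gh$. Such subvarieties of bounded degree form a bounded family, so only finitely many are defined over $k$.
\end{proof}

For $c>0$, let $\mathcal P_c\subset L_X$ be the set of classes $H$ which are ample on some model and satisfy $H^2\le c$ and $|K\cdot H|\le c$.

\begin{lem}\label{lem-bounded}
$\Bir(X)$ has finitely many orbits on $\mathcal P_c$.
\end{lem}

\begin{proof}
Let $H\in\mathcal P_c$ be ample on $S$. Since $\chi(\mathcal O_S)=\chi(\mathcal O_X)$, there are finitely many possible Hilbert polynomials for $(S,H)$. By Matsusaka--Mumford \cite{MM}, smooth polarized surfaces with a given Hilbert polynomial form a bounded family, in any characteristic. Thus a fixed multiple of $H$ embeds $S$ as a $k$-point of one of finitely many Hilbert schemes. It follows that the pairs $(S,H)$ fall into finitely many isomorphism classes over $k$. An isomorphism $(S,H)\simeq(S',H')$ induces an element of $\Bir(X)$ which sends $H$ to $H'$.
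\end{proof}

\begin{lem}\label{lem-compact}
Bounded subsets of $\N_X$ are totally bounded.
\end{lem}

\begin{proof}
Let $D$ range over a bounded subset of $\N_X$, and write $D=D_X-\sum m_pE_p$ as in \eqref{eq-decomp}. The class $D_X$ is nef, and $D_X\cdot h=D\cdot h$ is bounded. So $D_X$ ranges over a bounded subset of $N^1(X)_\RR$. Since $K\cdot D\le0$, there is a constant $b$ with
\[
\sum_pm_p=K\cdot D-K_X\cdot D_X\le b .
\]
Fix $\eta>0$ and an integer $n\ge b/\eta$. The set $\{p\mid m_p\ge\eta\}$ has at most $n$ elements. It is Galois-invariant, and with each point it contains all points below it. Hence each of its points is defined over the extension of $k$ of degree $n!$, and appears after fewer than $n$ blow-ups. Only finitely many points have these two properties. Let $F$ be the set of them; it does not depend on $D$. Then
\[
\Bigl\|\sum_{p\notin F}m_pE_p\Bigr\|^2=\sum_{p\notin F}m_p^2\le\eta b .
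\]
So our set lies within norm distance $\sqrt{\eta b}$ of a bounded subset of a finite-dimensional space. Since $\eta$ is arbitrary, it is totally bounded for the norm. By \eqref{eq-norm}, it is totally bounded for $d$.
\end{proof}

\subsection{Reduction of nef classes}
In this subsection, $X$ is geometrically rational. The next proposition plays the role that the cone conjecture plays for K3 surfaces.

\begin{prop}\label{prop-reduction}
For every $0<\epsilon\le1/2$, there is a constant $c$, depending only on $\epsilon$, such that each $D\in\N_X$ satisfies at least one of the following:
\begin{enumerate}
\item $D\cdot e<\epsilon$ for some $e\in\E_X$;
\item $D\cdot H\le c$ for some $H\in\mathcal P_c$.
\end{enumerate}
\end{prop}

We need two lemmas. Recall that a $K$-negative extremal ray of a smooth projective surface $S$ over $k$ is of one of three kinds \cite[Section III.2]{Kol}. It is spanned by a Galois orbit of disjoint $(-1)$-curves, which can be contracted to a smooth surface; or it is spanned by the fibers of a conic bundle, and $N^1(S)$ has rank two; or $S$ is a del Pezzo surface, and $N^1(S)$ has rank one.

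\begin{lem}\label{lem-mmp}
Let $D\in N^1(Y)_\RR$ be nef with $D^2>0$. There are a morphism of models $Y\to S$ and real numbers $\mu>0$ and $\nu\ge0$ such that
\begin{equation}\label{eq-normalform}
D=-\mu K_S+\nu f-\sum_pm_pE_p,\qquad 0\le m_p\le\mu .
\end{equation}
Here either $S$ is a del Pezzo surface and $\nu=0$, $f=0$, or $S$ is a conic bundle and $f$ is the class of a geometric fiber.
\end{lem}

\begin{proof}
The class $D$ is big and $K_Y$ is not pseudo-effective. So there is a $\mu>0$ such that $\Delta:=D+\mu K_Y$ is pseudo-effective and not big. We claim that some $K$-negative extremal ray $R$ satisfies $\Delta\cdot R\le0$.

If $\Delta$ is not nef, take an extremal ray with $\Delta\cdot R<0$. It is $K$-negative because $D$ is nef. If $\Delta=0$, take any $K$-negative extremal ray. If $\Delta$ is nef and nonzero, then $\Delta^2=0$, and $D\cdot\Delta>0$ by the Hodge index theorem. Hence $K_Y\cdot\Delta<0$. Write $\Delta$ as a finite sum of extremal classes of the closed cone of curves. Each of them is orthogonal to $\Delta$, and one of them is $K$-negative. This proves the claim.

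Suppose that $R$ gives a birational contraction $Y\to Y'$ of conjugate curves $E_p$. Their common intersection number $m$ with $D$ satisfies $0\le m\le\mu$, since $\Delta\cdot E_p=m-\mu$. The pushforward $D'$ of $D$ is nef with positive square, and
\[
\Delta=(D'+\mu K_{Y'})+(\mu-m)\sum E_p .
\]
So $D'+\mu K_{Y'}$ is again pseudo-effective and not big. We repeat the argument on $Y'$ with the same $\mu$.

After finitely many steps, we reach a surface $S$ on which the ray is of one of the other two kinds. The pseudo-effective class $D_S+\mu K_S$ is then zero on this ray. Hence it is zero in the del Pezzo case, and a nonnegative multiple of $f$ in the conic bundle case.
\end{proof}

\begin{lem}[cf.\ \cite{Tot2}]\label{lem-halphen}
Let $T$ be a model with $-K_T$ nef and $K_T^2=0$. Then $-K_T$ is proportional to the fiber class of a fibration of genus one.
\end{lem}

\begin{proof}
We first work on the rational surface $\overline T$. By Riemann--Roch, there is a divisor $A\in|-K_{\overline T}|$, and $A\ne0$. Since $A$ is nef and $A^2=0$, the line bundle $\mathcal O_A(A)$ has degree zero on each component of $A$. A numerically trivial line bundle on a projective scheme over $\overline k$ is torsion. Choose $n\ge1$ with $\mathcal O_A(nA)\simeq\mathcal O_A$. We get an exact sequence
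\[
0\to\mathcal O((n-1)A)\to\mathcal O(nA)\to\mathcal O_A\to0 .
\]
We have $h^2((n-1)A)=h^0(-nA)=0$ and $h^1(\mathcal O_A)=h^2(K_{\overline T})=1$. Hence $h^1(nA)\ge1$. Since $\chi(nA)=1$, we obtain $h^0(nA)\ge2$.

The linear system $|-nK_T|$ is defined over $k$. Its moving part $M\neq0$ satisfies $M\cdot A=0$ and $M^2\ge0$. By the Hodge index theorem, $M$ is proportional to $A$ and $M^2=0$. So $|M|$ has no base points, and its Stein factorization is a fibration. The fibers are orthogonal to $K_T$, so the genus is one.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-reduction}]
Write $D$ as in \eqref{eq-normalform}. In the conic bundle case, $-K_S\cdot f=2$. In both cases we therefore have
\begin{equation}\label{eq-a}
a:=-K\cdot D=\mu K_S^2+2\nu-\sum m_p\ \ge0
\end{equation}
and $1=D^2=\mu^2K_S^2+4\mu\nu-\sum m_p^2$. Combining the two gives
\begin{equation}\label{eq-key}
1=\mu a+2\mu\nu+\sum_pm_p(\mu-m_p).
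\end{equation}
Every term on the right is nonnegative. We distinguish three ranges of $\mu$.

\medskip\noindent
\emph{Small $\mu$: $\mu<\epsilon/2$.}
In the del Pezzo case, we would have $1\le\mu^2K_S^2\le9\mu^2<1$. So $S$ is a conic bundle, and $D\cdot f=2\mu<\epsilon$. The base is a conic over a finite field, hence $\PP^1_k$. Thus $f$ is a positive integral multiple of a vector in $\E_X$, and (1) holds.

\medskip\noindent
\emph{Intermediate $\mu$: $\epsilon/2\le\mu\le2/\epsilon$.}
In the del Pezzo case, $H:=-K_S$ lies in $\mathcal P_9$, and $D\cdot H\le18/\epsilon$.

In the conic bundle case, fix an integer $n>2/\epsilon^2$. By \eqref{eq-key}, we have $\nu\le1/\epsilon$ and $\nu/\mu\le1/(2\mu^2)<n$. By \eqref{eq-a}, we have $K_S^2\ge-2\nu/\mu>-2n$. Put
\[
H:=-K_S+nf=\mu^{-1}D_S+(n-\nu/\mu)f .
\]
The first expression shows that $H$ is positive on components of fibers. Since $D_S$ is nef, the second shows that it is positive on all other curves. Moreover,
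\[
0<H^2=K_S^2+4n\le9+4n,\qquad 0<-K_S\cdot H=K_S^2+2n\le9+2n .
\]
Thus $H$ is ample and lies in $\mathcal P_{9+4n}$. Finally,
\[
D\cdot H=\mu(K_S^2+2n)+2\nu\le(20+4n)/\epsilon .
\]
So (2) holds in both cases with $c:=(20+4n)/\epsilon$.

\medskip\noindent
\emph{Large $\mu$: $\mu>2/\epsilon$.}
In particular $\mu>4$. Set
\[
I:=\{p\mid m_p>\mu/2\},\qquad \alpha:=\sum_{p\in I}(\mu-m_p),\qquad \beta:=\sum_{p\notin I}m_p .
\]
Since $m_p(\mu-m_p)\ge\frac\mu2\min(m_p,\mu-m_p)$, equation \eqref{eq-key} yields
\begin{equation}\label{eq-small}
2a+4\nu+\alpha+\beta\le2/\mu .
\end{equation}
The set $I$ is Galois-invariant, and with each point it contains all points below it. Blowing up the points of $I$ thus gives a model $T$ with morphisms $Y\to T\to S$. Equation \eqref{eq-a} becomes
\[
a=\mu K_T^2+2\nu+\alpha-\beta .
\]
By \eqref{eq-small}, we get $|K_T^2|\le2/\mu^2<1$. Hence $K_T^2=0$. The pushforward of $D$ to $T$ is the nef class
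\begin{equation}\label{eq-DT}
D_T=-\mu K_T+\nu f+\sum_{p\in I}(\mu-m_p)E_p ,
\end{equation}
and therefore
\begin{equation}\label{eq-deep}
D\cdot(-K_T)=2\nu+\alpha\le2/\mu<\epsilon .
\end{equation}

We claim that $-K_T$ is nef. Otherwise, there is an integral curve $\Gamma\subset\overline T$ with $K_T\cdot\Gamma\ge1$. By Riemann--Roch, there is an $A\in|-K_{\overline T}|$, and $\Gamma$ must be a component of $A$. Since $f$ is nef, we get $f\cdot\Gamma\le f\cdot A\le2$.

We also have $E_p\cdot\Gamma\le2$ for each $p\in I$. To see this, factor $\overline T\to\overline S$ into point blow-ups, and let $T'$ be the surface on which $p$ is blown up. If $\Gamma$ is contracted in $T'$, then $E_p\cdot\Gamma\le0$. If not, then $E_p\cdot\Gamma$ is the multiplicity at $p$ of the image $\Gamma'\subset T'$. The curve $\Gamma'$ is a component of the image $A'\in|-K_{T'}|$ of $A$. Since $T'$ is rational,
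\[
p_a(\Gamma')=h^0(K_{T'}+\Gamma')\le h^0(K_{T'}+A')=1 .
\]
So $\Gamma'$ has no point of multiplicity greater than two.

Now \eqref{eq-DT} and \eqref{eq-small} give
\[
0\le D_T\cdot\Gamma\le-\mu+2\nu+2\alpha\le-\mu+4/\mu<0 .
\]
This contradiction proves the claim. By Lemma \ref{lem-halphen}, $-K_T$ is a positive integral multiple of some $e\in\E_X$. Then \eqref{eq-deep} gives (1).
\end{proof}

\subsection{Reduction implies geometrical finiteness}\label{sec-cases}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Put $G:=\Bir(X)$. The action is proper by Lemma \ref{lem-proper}. We may replace $X$ by the output of a minimal model program. If $\kappa(X)\le0$, we can then choose the ample class $h$ with $K_X\cdot h\le0$, so that $o\in\N_X$. Indeed, for $\kappa(X)=0$ we have $K_X\equiv0$; for a del Pezzo surface we take $-K_X$; and for a conic bundle we add many fibers to an ample class.

In Cases (1) and (2), we apply Theorem \ref{thm-general} to $\N_X$ and $\E_X$. Its condition (1) is Lemma \ref{lem-compact}. Its condition (2) holds because each $e\in\E_X$ is nef with $K\cdot e\le0$. By Lemma \ref{lem-bounded}, its condition (3) follows from the conclusion of Proposition \ref{prop-reduction}, where $c$ may now also depend on $X$. Indeed, $D\cdot H\le c$ bounds the distance from $D$ to $H/\sqrt{H^2}$.

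\medskip\noindent
\textbf{Case (1): $X$ is geometrically rational.}
Proposition \ref{prop-reduction} applies directly.

\medskip\noindent
\textbf{Case (2): $\kappa(X)=0$.}
We verify the same conclusion. Since $K_X\equiv0$, the inequality $K\cdot D\le0$ forces all multiplicities of $D\in\N_X$ over $X$ to vanish. So $\N_X$ lies in the finite-dimensional hyperbolic space $\HH'$ of the lattice $L':=N^1(X)$. By adjunction, every negative curve on $\overline X$ has square $-2$. Fix $D\in\N_X$ and $0<\epsilon\le1/2$.

Suppose that $D\cdot e<\epsilon$ for a primitive isotropic $e\in L'$. If $e$ is not nef, then $e\cdot\Gamma\le-1$ for some $(-2)$-curve $\Gamma\subset\overline X$. The reflected class $e':=e+(e\cdot\Gamma)\Gamma$ is isotropic, with $D\cdot e'\le D\cdot e$ and $e\cdot e'\ge1$. This contradicts \eqref{eq-disj}, applied in $N^1(\overline X)_\RR$. So $e$ is nef. On a minimal surface of Kodaira dimension zero, a nonzero integral nef class of square zero is proportional to the fiber class of a fibration of genus one; see \cite{BS} for a statement in all characteristics. The fibration descends to $k$ because its class is Galois-invariant. Hence $e\in\E_X$.

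Suppose now that there is no such $e$. By reduction theory \cite{Bor}, the set
\[
\{x\in\HH'\mid x\cdot e\ge\epsilon\text{ for all primitive isotropic }e\in L'\}
\]
is covered by the ${\rm O}^+(L')$-translates of a compact set $\Omega$. Consider the hyperplanes $v^\perp$, where $v$ lies in the dual lattice of $L'$ and $-2\le v^2<0$. They form a locally finite ${\rm O}^+(L')$-invariant arrangement in $\HH'$. Finitely many of its chambers have a closure which meets $\Omega$. Choose integral vectors $h_1,\dots,h_s$ in the open cones over these chambers.

The orthogonal projection of a $(-2)$-curve to $L'_\RR$ lies in the dual lattice and has square at least $-2$. So each open chamber either consists of ample classes or contains none. Being a limit of ample classes, $D$ lies in the closure of an ample chamber. Choose $\gamma\in{\rm O}^+(L')$ with $\gamma D\in\Omega$. Then some $H:=\gamma^{-1}h_j$ is ample. The numbers $H^2=h_j^2$ and $D\cdot H=\gamma D\cdot h_j$ are bounded independently of $D$, and $K\cdot H=0$. This is the required conclusion.

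\medskip\noindent
\textbf{Case (3): the remaining surfaces.}
If $G$ is finite, we take for $C$ a fixed point. This covers $\kappa(X)=2$, where $G$ fixes the nef and big class $K_X$.

Otherwise, $G$ is infinite and fixes a vector $e\in\E_X$. This is the class of the canonical fibration if $\kappa(X)=1$, and the class of the ruling if $\overline X$ is ruled over a curve of positive genus. Let $N$ be the hyperbolic space of $N^1(X)$ in the first case, and the closure of $\N_X$ in the second. The set $C:=\{x\in N\mid x\cdot e\le o\cdot e\}$ is closed, convex and invariant. Its closed balls are compact, and it lies in an open horoball at $e$. A subgroup fixing $e$ and a non-proportional isotropic vector fixes a point of $\HH_X$, so it is finite. Thus $e$ is the only parabolic point, and the theorem holds in this case as well.
\end{proof}

\section{Applications}\label{sec-appl}

\subsection{Negatively curved properties}

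\begin{cor}\label{cor-relhyp}
$\Bir(X)$ is hyperbolic relative to finitely many stabilizers $P_1,\dots,P_s$ of fibrations of genus zero or one. It is non-elementary unless it is virtually cyclic or preserves such a fibration. In particular, $\Bir(\PP^2_k)$ is non-elementary relatively hyperbolic.
\end{cor}

\begin{proof}
Combine Theorems \ref{thm-main} and \ref{thm-hruska}. The Cremona group contains the group $\GL_2(\ZZ)$ of monomial maps. So it is not virtually cyclic, and it contains loxodromic elements.
\end{proof}

\begin{cor}\label{cor-acyl}
Let $F$ be a finite generating set of $\Bir(X)$ relative to $P_1,\dots,P_s$. The Cayley graph of $\Bir(X)$ with respect to $F\cup P_1\cup\dots\cup P_s$ is Gromov hyperbolic, and the action on it is acylindrical. An element acts loxodromically on this graph if and only if its dynamical degree is greater than $1$.
\end{cor}

\begin{proof}
The first sentence holds for every relatively hyperbolic group \cite[Proposition 5.2]{Osi2}. The loxodromic elements for the graph are the elements of infinite order which lie in no conjugate of a $P_i$ \cite{Osi1,Osi2}. An element of infinite order acts on the proper space $C$ as a parabolic or a loxodromic isometry. It is parabolic exactly when it lies in a conjugate of some $P_i$. Finally, the translation length on $\HH_X$ is the logarithm of the dynamical degree \cite{Can}.
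\end{proof}

\subsection{Finiteness properties}
Recall that a group is of type $\mathrm F_n$ if it has a classifying space with finite $n$-skeleton. It is of type $\mathrm F_\infty$ if this holds for all $n$. We use two facts about a finitely generated group $G$ which is hyperbolic relative to $P_1,\dots,P_s$. Each $P_i$ is finitely generated \cite[Proposition 2.29]{Osi1}, and $G$ is of type $\mathrm F_n$ if and only if all the $P_i$ are \cite{Pat}.

\begin{lem}\label{lem-stab}
Let $e\in\E_X$. If $e$ has genus one, then $\Bir(X)_e$ is finitely generated and virtually abelian. If $e$ has genus zero, then $\Bir(X)_e$ is not finitely generated.
\end{lem}

\begin{proof}
A fibration of genus one has a unique relatively minimal model $Y$, on which $\Bir(X)_e$ acts by automorphisms. The action on $N^1(Y)$ has a finite kernel by Lemma \ref{lem-proper}. Its image is a discrete group fixing an isotropic vector, so it is finitely generated and virtually abelian. The same then holds for $\Bir(X)_e$.

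Let $Y\to B$ have genus zero, and put $F:=k(B)$. Since $\Aut(B)$ is finite, the automorphism group of the generic fiber has finite index in $\Bir(X)_e$. The generic fiber is a smooth conic, so this group is $A^\times/F^\times$ for a quaternion algebra $A$ over $F$. It acts on $A$ by conjugation, and $u\in A^\times$ has trace $\mathrm{trd}(u)^2/\mathrm{nrd}(u)$. If the group were finitely generated, there would be a finite set of places of $F$ outside which all these traces are integral. But $A$ splits at almost every place $v$. At such a place, the trace is non-integral on a nonempty open subset of $(A\otimes F_v)^\times$, and this subset meets $A$.
\end{proof}

\begin{cor}\label{cor-fg}
The following are equivalent:
\begin{enumerate}
\item $\Bir(X)$ is finitely generated;
\item $\Bir(X)$ is of type $\mathrm F_\infty$;
\item no model of $X$ has a fibration of genus zero.
\end{enumerate}
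\end{cor}

\begin{proof}
By Lemma \ref{lem-stab}, a fibration of genus zero gives a maximal parabolic subgroup which is not finitely generated. So (1) implies (3). If (3) holds, then all the $P_i$ are finitely generated and virtually abelian. Hence $\Bir(X)$ is finitely generated by Theorem \ref{thm-hruska}, and it is of type $\mathrm F_n$ for all $n$. Clearly (2) implies (1).
\end{proof}

Now let $k=\FF_q$ and $X=\PP^2_k$, and put $R:=k[x,(x^q-x)^{-1}]$.

\begin{thm}\label{thm-split}
The representation $\Cr_q^{\spl}\to\Isom(\HH_X)$ is geometrically finite. Up to conjugacy, its maximal parabolic subgroups are $\PGL_2(R)\rtimes\PGL_2(k)$ and finitely many finitely generated virtually abelian groups. The group $\Cr_q^{\spl}$ is of type $\mathrm F_q$ and not of type $\mathrm F_{q+1}$.
\end{thm}

\begin{proof}
Call a model $S$ \emph{split} if it is dominated by a surface $Y$ obtained from $\PP^2_k$ by successively blowing up $k$-rational points. Let $V\subset(L_X)_\RR$ be the union of the spaces $N^1(S)_\RR$ over all split models. The Galois group acts trivially on $\Pic(\overline Y)$, so it preserves each negative curve. Hence $Y\to S$ is also a sequence of blow-ups of rational points. It follows that $V$ is spanned by $N^1(S)$ and the classes $E_p$ of the rational points $p$ over $S$.

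Consequently, an isomorphism between two split models induces an element of $\Bir(X)$ which preserves $V$. Moreover, $g\in\Bir(X)$ preserves $V$ if and only if its base points on one, or equivalently any, split model are all rational. In particular, $\Cr_q^{\spl}$ is the stabilizer of $V$.

We apply Theorem \ref{thm-general} to $\Cr_q^{\spl}$, $\N_X\cap V$ and $\E_X\cap V$. Properness and conditions (1) and (2) are inherited. For $D\in\N_X\cap V$, we run the proof of Proposition \ref{prop-reduction} on a split model $Y$. Then $S$ and $T$ are split, so the resulting class $e$ lies in $V$, or the resulting class $H$ is ample on a split model. By the previous paragraph and the proof of Lemma \ref{lem-bounded}, such classes $H\in\mathcal P_c$ form finitely many $\Cr_q^{\spl}$-orbits. This gives condition (3), and hence geometrical finiteness.

The stabilizers of classes of genus one are finitely generated and virtually abelian by Lemma \ref{lem-stab}. A class of genus zero in $V$ defines a fibration on a split model. Contracting $(-1)$-curves in its fibers gives a Hirzebruch surface over $k$. Elementary transformations at rational points then lead to $\PP^1\times\PP^1$. So these classes form a single orbit, represented by the projection $(x,y)\mapsto x$.

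The stabilizer of this projection in $\Bir(X)$ is $\PGL_2(k(x))\rtimes\PGL_2(k)$, and the second factor lies in $\Cr_q^{\spl}$. Represent an element of the first factor by a matrix $M$ over $k[x]$ with coprime entries. If $\det M$ has a root outside $k$, then there is a non-rational base point over this root. Otherwise, all base points lie over rational points of $\PP^1$. Near such a point, with local parameter $t$, the Smith normal form reduces the map to $(t,y)\mapsto(t,t^ny)$, whose base points are rational. Thus the stabilizer in $\Cr_q^{\spl}$ is $\PGL_2(R)\rtimes\PGL_2(k)$.

This group contains $\SL_2(R)/\{\pm1\}$ with finite index. The ring $R$ consists of the functions on $\PP^1_k$ which are regular outside $q+1$ places. If $R'$ is the ring of functions regular outside $s\ge1$ places of a global function field, then $\SL_2(R')$ is of type $\mathrm F_{s-1}$ and not of type $\mathrm F_s$ \cite{Stu,BKW}. So all the peripheral subgroups are of type $\mathrm F_q$, and one of them is not of type $\mathrm F_{q+1}$. By Theorem \ref{thm-hruska}, $\Cr_q^{\spl}$ is finitely generated, and the last claim follows from \cite{Pat}.
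\end{proof}

\subsection{Limit sets and convex-cocompact groups}

\begin{thm}\label{thm-limit}
Suppose that $X$ is geometrically rational or $\kappa(X)=0$.
\begin{enumerate}
\item $\Bir(X)$ has finitely many orbits on $\E_X$.
\item Let $\xi\in(L_X)_\RR$ be nef and nonzero, with $\xi^2=0$ and $K\cdot\xi\le0$. Then $\xi$ is either proportional to a vector of $\E_X$ or a conical limit point.
\item $\Bir(X)$ is convex-cocompact if and only if no model has a fibration of genus zero and every fibration of genus one has a finite stabilizer.
\end{enumerate}
\end{thm}

\begin{proof}
We saw in Section \ref{sec-cases} that Theorem \ref{thm-general} applies to $\N_X$ and $\E_X$. This gives (1). It also gives (2), because $[o,\xi)\subset\N_X$. By Lemma \ref{lem-parabolic}, a geometrically finite representation is convex-cocompact exactly when it has no parabolic point. So (3) follows from Theorem \ref{thm-main} and Lemma \ref{lem-stab}.
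\end{proof}

\subsection{Examples}

\begin{eg}
For $X=\PP^2_k$, one maximal parabolic subgroup is the Jonqui\`eres group $\PGL_2(k(x))\rtimes\PGL_2(k)$. It is infinitely generated and contains nonabelian free groups. Neither is possible for a cusp of a Kleinian group in finite dimension. Nevertheless, by Lemma \ref{lem-thick}, it acts cocompactly on a horosphere in the closure of $\N_X$.
\end{eg}

\begin{eg}
The field must be finite in Theorem \ref{thm-main}. Over any field $k'$, the stabilizers of the two projections of $\PP^1\times\PP^1$ both contain $\PGL_2(k')\times\PGL_2(k')$. Distinct maximal parabolic subgroups of a relatively hyperbolic group have a finite intersection. So for infinite $k'$, the Cremona group is not hyperbolic relative to the stabilizers of fibrations.
\end{eg}

\begin{eg}
If $X$ is minimal with $\kappa(X)=0$, then $\Bir(X)=\Aut(X)$, and the set $C$ lies in the hyperbolic space of $N^1(X)$. Theorem \ref{thm-main} then gives geometrical finiteness in the classical sense. For finite ground fields, this includes supersingular K3 surfaces and Enriques surfaces in characteristic $2$, which are excluded in \cite{Kik}.
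\end{eg}

\begin{thebibliography}{BKW}

\bibitem[BS]{BS} F. Bernasconi and L. Stigant, \emph{Semiampleness for Calabi--Yau surfaces in positive and mixed characteristic}, Nagoya Math. J. \textbf{250} (2023).

\bibitem[BC]{BC} J. Blanc and S. Cantat, \emph{Dynamical degrees of birational transformations of projective surfaces}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem[Bor]{Bor} A. Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem[Bow]{Bow} B. H. Bowditch, \emph{Geometrical finiteness for hyperbolic groups}, J. Funct. Anal. \textbf{113} (1993).

\bibitem[BKW]{BKW} K.-U. Bux, R. K\"ohl and S. Witzel, \emph{Higher finiteness properties of reductive arithmetic groups in positive characteristic: the rank theorem}, Ann. of Math. \textbf{177} (2013).

\bibitem[Can]{Can} S. Cantat, \emph{Sur les groupes de transformations birationnelles des surfaces}, Ann. of Math. \textbf{174} (2011).

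\bibitem[CL]{CL} S. Cantat and S. Lamy, \emph{Normal subgroups in the Cremona group}, Acta Math. \textbf{210} (2013).

\bibitem[DGO]{DGO} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017).

\bibitem[DSU]{DSU} T. Das, D. Simmons and M. Urba\'nski, \emph{Geometry and dynamics in Gromov hyperbolic metric spaces}, Math. Surveys Monogr. \textbf{218}, Amer. Math. Soc., 2017.

\bibitem[DF]{DF} J. Diller and C. Favre, \emph{Dynamics of bimeromorphic maps of surfaces}, Amer. J. Math. \textbf{123} (2001).

\bibitem[GLU]{GLU} A. Genevois, A. Lonjou and C. Urech, \emph{Cremona groups over finite fields, Neretin groups, and non-positively curved cube complexes}, arXiv:2110.14605.

\bibitem[Hru]{Hru} G. C. Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. \textbf{10} (2010).

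\bibitem[Isk]{Isk} V. A. Iskovskikh, \emph{Factorization of birational maps of rational surfaces from the viewpoint of Mori theory}, Russian Math. Surveys \textbf{51} (1996).

\bibitem[Kik]{Kik} K. Kikuta, \emph{Geometrical finiteness for automorphism groups via cone conjecture}, arXiv preprint, 2024.

\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Lon1]{Lon1} A. Lonjou, \emph{Non simplicit\'e du groupe de Cremona sur tout corps}, Ann. Inst. Fourier \textbf{66} (2016).

\bibitem[Lon2]{Lon2} A. Lonjou, \emph{Pavage de Vorono\"{\i} associ\'e au groupe de Cremona}, arXiv:1710.01368.

\bibitem[Lon3]{Lon3} A. Lonjou, \emph{Sur l'hyperbolicit\'e de graphes associ\'es au groupe de Cremona}, \'Epijournal G\'eom. Alg\'ebrique \textbf{3} (2019), Art. 11.

\bibitem[Man]{Man} Yu. I. Manin, \emph{Cubic forms}, 2nd ed., North-Holland, 1986.

\bibitem[MM]{MM} T. Matsusaka and D. Mumford, \emph{Two fundamental theorems on deformations of polarized varieties}, Amer. J. Math. \textbf{86} (1964).

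\bibitem[Osi1]{Osi1} D. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. \textbf{179} (2006).

\bibitem[Osi2]{Osi2} D. Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. \textbf{368} (2016).

\bibitem[Pat]{Pat} H. Patil, \emph{Finiteness properties and relatively hyperbolic groups}, arXiv:2308.08353.

\bibitem[SB]{SB} N. I. Shepherd-Barron, \emph{Some effectivity questions for plane Cremona transformations}, arXiv:1311.6608.

\bibitem[Stu]{Stu} U. Stuhler, \emph{Homological properties of certain arithmetic groups in the function field case}, Invent. Math. \textbf{57} (1980).

\bibitem[Tak]{Tak} T. Takatsu, \emph{Blown-up boundaries associated with ample cones of K3 surfaces}, Nagoya Math. J. \textbf{260} (2025).

\bibitem[Tot1]{Tot1} B. Totaro, \emph{The cone conjecture for Calabi--Yau pairs in dimension two}, arXiv:0901.3361; Duke Math. J. \textbf{154} (2010).

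\bibitem[Tot2]{Tot2} B. Totaro, \emph{Moving codimension-one subvarieties over finite fields}, Amer. J. Math. \textbf{131} (2009).

\end{thebibliography}
\end{document}
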